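\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[unicode,pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\km}{\mathfrak m}
\newcommand{\red}{\mathrm{red}}

\begin{document}

\title{Stein algebras without Oka theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Benoist's anti-equivalence between Stein spaces of arbitrary dimension and Stein algebras with all $\CC$-algebra morphisms. Two polynomial recurrences replace both Oka theory and the reduction to finite dimension. The argument applies to the characters of any commutative Fr\'echet algebra.
\end{abstract}
\maketitle

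\section*{Introduction}

In this note, complex spaces are Hausdorff and second-countable. They may have nilpotents, and their dimension may be infinite. Such a space $S$ is \textit{Stein} when its coherent sheaves have no higher cohomology. The algebra $\cO(S)$, with its canonical Fr\'echet topology \cite[V, \S 6]{GR}, is then a \textit{Stein algebra}.

Affine varieties and their morphisms can be read off from their rings of functions. A theorem of Benoist \cite[Theorem 0.1]{Benoist} says that the same holds for Stein spaces, without reference to the topology of these rings. Our aim is to prove it more simply.

\begin{thm}[Theorem \ref{equiv}]
\label{main}
The functor $S\mapsto\cO(S)$ is an anti-equivalence from the category of Stein spaces and holomorphic maps to the category of Stein algebras and $\CC$-algebra morphisms.
\end{thm}

The version of this statement with \emph{continuous} morphisms is due to Forster \cite[Satz~1]{Forster}, so the issue is automatic continuity. Forster settled it in finite dimension \cite[Theorem~5]{ForsterU}, and Markoe \cite{Markoe} and Ephraim \cite{Ephraim} relaxed his hypothesis.

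Benoist reduces the general case to Forster's by constructing a holomorphic map $S\to\CC^2$ with finite-dimensional fibers. His construction is a transfinite induction over the intersections of the irreducible components of $S$. It rests on Forstneri\v{c}'s Oka principle with interpolation \cite[Theorem 5.4.4]{Forstneric} and on the Oka domains of Forstneri\v{c} and Wold \cite{FW}, which build on work of Kusakabe~\cite{Kusakabe}.

We neither use nor recover this map, and we do not need the finite-dimensional case. It is immediate from the definition of a Stein space that a character of $\cO(S)$ agrees with a point evaluation on any given finite set of functions. We show that this property alone forces continuity.

\begin{thm}[Theorem \ref{key}]
\label{keyintro}
Let $\chi$ be a character of a separable commutative Fr\'echet algebra $A$. Suppose that, on each finite subset of $A$, it agrees with some continuous character. Then $\chi$ is continuous.
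\end{thm}

For $A=\cO(S)$, the proof runs as follows. A first recurrence produces a dense sequence of functions that are bounded on each fiber of a single function $f_0$. A second recurrence shows that, for any $g\in A$, the character $\chi$ is continuous on the functions that are bounded on $\{f_0=\chi(f_0),\ g=\chi(g)\}$. These include both $g$ and the dense sequence, and the theorem follows. The two steps use only completeness and the triangle inequality.

Several ideas come from earlier work. Passing to a fiber selected by $\chi$ is the method of \cite{Ephraim} and \cite{Benoist}. Lemma~\ref{solve} is a variant of the Mittag-Leffler arguments of Arens \cite{Arens} and of Dixon and Esterle \cite{DE}. Dixon and Esterle had the idea of inserting elements of the dense kernel of a discontinuous character into a recurrence that is solved backwards, and they related the problem to Fatou--Bieberbach maps. Our estimates are modelled on the familiar ones for attracting basins of H\'enon-type maps (compare \cite{RR}). What we add is the preliminary passage to a fiber on which these kernel elements can be chosen bounded.

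Combined with a theorem of Arens, Theorem \ref{keyintro} also gives a positive answer to Michael's question \cite{Michael} whether all characters of commutative Fr\'echet algebras are continuous (Theorem \ref{michael}; see \cite{Esterle} for a survey). Positive answers have been announced before by other methods, recently in a preprint of Patel \cite{Patel}, which lists Stein algebras among its applications. We have not verified those arguments and do not use them.

Section \ref{sec1} explains how to solve recurrences in a Fr\'echet algebra. Section \ref{sec2} proves Theorem \ref{keyintro}, and Section \ref{sec3} derives Theorem \ref{main} from it.

\section{A tool from the theory of Fr\'echet algebras}
\label{sec1}

Algebras are commutative unital $\CC$-algebras, and a \textit{character} is an algebra morphism to $\CC$. A \textit{Fr\'echet algebra} is a complete Hausdorff topological algebra $A$ whose topology is given by submultiplicative seminorms $\|\cdot\|_0\leq\|\cdot\|_1\leq\cdots$.

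We denote by $M$ the set of continuous characters of $A$, and we write $a(s):=s(a)$ for $a\in A$ and $s\in M$. For each $s\in M$, all large enough $n$ satisfy
\begin{equation}
\label{bound}
|a(s)|\leq\|a\|_n\quad\text{for all }a\in A.
\end{equation}
Indeed, continuity gives this inequality up to a constant factor, which one removes by applying it to the powers of $a$.

The next lemma solves infinite triangular systems of equations. Each polynomial in it involves only finitely many variables, and $P(h)$ denotes the result of substituting $h_j$ for $X_j$ in $P$ for all $j$.

\begin{lem}
\label{solve}
Let $h=(h_n)_{n\geq0}$ be a sequence in a Fr\'echet algebra $A$. For each $n\geq 0$, let $\cP_n\subset A[X_{n+1},X_{n+2},\dots]$ be a set of polynomials such that
\[
\inf_{P\in\cP_n}\|P(h)-h_n\|_n=0.
\]
Then there are polynomials $P_n\in\cP_n$ and a sequence $a=(a_n)_{n\geq0}$ in $A$ such that
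\[
a_n=P_n(a)\quad\text{and}\quad\|a_n-h_n\|_n\leq2^{-n}\qquad\text{for all }n\geq0.
\]
In particular, $a_n-h_n\to0$ in $A$.
\end{lem}

\begin{proof}
Suppose that $P_0,\dots,P_{m-1}$ have been chosen. For $x\in A$, define a sequence $b^m(x)$ by setting $b^m_n(x):=h_n$ for $n>m$, then $b^m_m(x):=x$, and then successively $b^m_n(x):=P_n(b^m(x))$ for $n=m-1,\dots,0$. Only finitely many entries depend on $x$. They are polynomials in $x$ with coefficients in $A$, hence are continuous for the seminorm $\|\cdot\|_m$. We can therefore choose $P_m\in\cP_m$ such that
\[
\|b^m_n(P_m(h))-b^m_n(h_m)\|_m\leq2^{-m-1}\quad\text{for all }n.
\]

Set $a^m:=b^m(h_m)$. By construction $a^{m+1}=b^m(P_m(h))$, so the inequality reads $\|a^{m+1}_n-a^m_n\|_m\leq2^{-m-1}$. Thus $a^m_n$ has a limit $a_n\in A$ as $m\to\infty$. The equation $a^m_n=P_n(a^m)$ holds for $m>n$ and passes to the limit. Finally, $a^n_n=h_n$ gives $\|a_n-h_n\|_n\leq\sum_{m\geq n}2^{-m-1}=2^{-n}$.
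\end{proof}

\section{Functions that are bounded on fibers}
\label{sec2}

We now prove the continuity criterion, from two lemmas established just after it. Subspaces of $A$ always carry the topology induced by $A$.

\begin{thm}
\label{key}
Let $\chi$ be a character of a separable Fr\'echet algebra $A$. Suppose that, on each finite subset of $A$, it agrees with some continuous character. Then $\chi$ is continuous.
\end{thm}

\begin{proof}
Let $(f_n)_{n\geq0}$ be the dense sequence given by Lemma \ref{dominate} below, and let $V\subset A$ be its linear span. For $g\in A$, consider the fiber
\[
Z:=\{s\in M\mid f_0(s)=\chi(f_0)\text{ and }g(s)=\chi(g)\}.
\]
All elements of $V+\CC g$ are bounded on $Z$. Our hypothesis, applied to the sets $\{f_0,g,a,b\}$ with $a,b\in A$, shows that $Z$ satisfies the assumption of Lemma \ref{trap}. Hence $\chi$ is continuous on $V+\CC g$, for every $g\in A$.

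In particular, $\chi|_V$ extends to a continuous linear form $\psi$ on $A$. For any $g\in A$, the forms $\chi$ and $\psi$ are continuous on $V+\CC g$ and agree on its dense subspace $V$, so $\chi(g)=\psi(g)$. Thus $\chi=\psi$.
\end{proof}

\begin{lem}
\label{dominate}
Let $A$ be a separable Fr\'echet algebra. There are a dense sequence $(f_n)_{n\geq0}$ in $A$ and constants $R_n\geq1$ such that
\[
|f_n(s)|\leq R_n\max(2,|f_0(s)|)\quad\text{for all }n\geq0\text{ and }s\in M.
\]
\end{lem}

\begin{proof}
Let $(h_n)_{n\geq0}$ list a countable dense subset of $A$, each element being repeated infinitely often. Set $R_n:=1+\|h_n\|_n$. Let $\cP_n$ consist of the polynomials
\[
X_m+(X_{n+1}/R_{n+1})^d\quad\text{with }m>n,\ d\geq2\text{ and }R_n+R_m\leq2^{d-1}.
\]
The hypothesis of Lemma \ref{solve} holds: choose $m>n$ with $h_m=h_n$ and let $d\to\infty$, noting that $\|h_{n+1}/R_{n+1}\|_n<1$. We obtain elements $f_n\in A$ with $\|f_n-h_n\|_n\leq2^{-n}$, and integers $m_n>n$ and $d_n\geq2$, such that
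\begin{equation}
\label{rec1}
(f_{n+1}/R_{n+1})^{d_n}=f_n-f_{m_n}\quad\text{and}\quad R_n+R_{m_n}\leq2^{d_n-1}.
\end{equation}
Each $h_j$ is the limit of a subsequence of $(f_n)$, so $(f_n)$ is dense.

Fix $s\in M$, and set $\mu_n:=|f_n(s)|/R_n$ and $\mu:=\sup_n\mu_n$. We must show that $\mu\leq\max(2,|f_0(s)|)$, so assume that $\mu>2$. As $\|f_n\|_n\leq R_n$, inequality \eqref{bound} gives $\mu_n\leq1$ for large $n$. The supremum is therefore attained. If $\mu=\mu_{n+1}$ for some $n\geq0$, then \eqref{rec1} yields
\[
\mu^{d_n}\leq(R_n+R_{m_n})\mu\leq2^{d_n-1}\mu,
\]
which contradicts $\mu>2$. Hence $\mu=\mu_0\leq|f_0(s)|$.
\end{proof}

\begin{lem}
\label{trap}
Let $\chi$ be a character of a Fr\'echet algebra $A$, and let $Z\subset M$. Assume that for all $a,b\in A$, some $s\in Z$ satisfies $a(s)=\chi(a)$ and $b(s)=\chi(b)$. Then $\chi$ is continuous on the subalgebra $B\subset A$ of elements that are bounded on $Z$.
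\end{lem}

\begin{proof}
Suppose not. The kernel of a discontinuous linear form is dense, so $1$ lies in the closure of $B\cap\ker(\chi)$. Set $h_n:=1$ for all $n$, and let $\cP_n$ consist of the polynomials
\[
2X_{n+2}-yX_{n+1}^d\quad\text{with }y\in B\cap\ker(\chi),\ d\geq1\text{ and }\sup_Z|y|\leq2^{d-1}.
\]
Such a polynomial $P$ satisfies $P(h)-h_n=1-y$, and every $y\in B\cap\ker(\chi)$ is allowed for large $d$. So Lemma \ref{solve} applies. It gives a sequence $(t_n)_{n\geq0}$ converging to $1$ in $A$, as well as $y_n\in A$ and $d_n\geq 1$, such that
\begin{equation}
\label{rec2}
2t_{n+2}=t_n+y_nt_{n+1}^{d_n},\qquad\chi(y_n)=0,\qquad\sup_Z|y_n|\leq2^{d_n-1}.
\end{equation}

Applying $\chi$ gives $\chi(t_{n+2})=\chi(t_n)/2$, so $\chi(t_n)\to0$. Fix $N$ such that $\chi(t_N)$ and $\chi(t_{N+1})$ have modulus at most $1/2$. By assumption, there is $s\in Z$ such that $t_N(s)$ and $t_{N+1}(s)$ have modulus at most $1/2$. Whenever $t_n(s)$ and $t_{n+1}(s)$ have modulus at most $1/2$, we deduce from \eqref{rec2} that
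\[
2|t_{n+2}(s)|\leq\tfrac12+2^{d_n-1}\cdot2^{-d_n}=1.
\]
By induction, $|t_n(s)|\leq1/2$ for all $n\geq N$. But $t_n(s)\to1$ because $s$ is continuous. This is a contradiction.
\end{proof}

\section{Characters and morphisms of Stein algebras}
\label{sec3}

We use the following classical facts about Stein spaces $S$ and $S'$.
\begin{enumerate}
\item[(a)] If $g_1,\dots,g_r\in\cO(S)$ generate the ideal sheaf $\cI$, they generate the ideal $H^0(S,\cI)$ of $\cO(S)$. If $T\subset S$ is a closed complex subspace, then $\cO(S)\to\cO(T)$ is surjective. These follow from the vanishing of $H^1$ for the kernel of $\cO_S^r\to\cI$ and for the ideal sheaf of $T$.
\item[(b)] The restriction maps $\cO(S)\to\cO(T)$ are continuous. In particular, so are the jet maps $j_{s,k}:\cO(S)\to\cO_{S,s}/\km_s^k$, where $\km_s$ is the maximal ideal of $\cO_{S,s}$. If $S$ is reduced, the topology of $\cO(S)$ is that of uniform convergence on compact sets. See \cite[V, \S 6]{GR}.
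\item[(c)] Pull-back is a bijection from the holomorphic maps $S\to S'$ to the \emph{continuous} algebra morphisms $\cO(S')\to\cO(S)$ \cite[Satz 1]{Forster}. In particular, the continuous characters of a Stein algebra are the point evaluations.
\end{enumerate}

\begin{thm}
\label{characters}
If $S$ is a Stein space, every character $\chi$ of $\cO(S)$ is the evaluation at a point of $S$.
\end{thm}

\begin{proof}
Let $g_1,\dots,g_r\in\cO(S)$. The functions $g_i-\chi(g_i)$ lie in the proper ideal $\ker(\chi)$, so they have a common zero by (a). Thus $\chi$ agrees with a point evaluation on each finite subset of $\cO(S)$.

In particular, $\chi$ kills every function that vanishes at all points. It therefore factors through the surjection $\cO(S)\to\cO(S^{\red})$, and we can suppose $S$ reduced. By (b), the supremum seminorms on a compact exhaustion of $S$ then make $\cO(S)$ a Fr\'echet algebra. It is separable, being a subspace of the separable metrizable space of continuous functions on $S$. So $\chi$ is continuous by Theorem \ref{key}, and is a point evaluation by (c).
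\end{proof}

We pass from characters to morphisms by a standard closed graph argument, with jets taking care of nilpotents. It replaces the criterion \cite[Theorem 3]{Forster} that is quoted at this point in \cite{Benoist}.

\begin{thm}
\label{continuity}
If $S$ and $S'$ are Stein spaces, every algebra morphism $\xi:\cO(S')\to\cO(S)$ is continuous.
\end{thm}

\begin{proof}
Fix $s\in S$ and $k\geq1$. Theorem \ref{characters} gives $s'\in S'$ with $\xi(f)(s)=f(s')$ for all $f\in\cO(S')$.

The ideal sheaf $\cI$ of the point $s'$ is generated by finitely many global functions. Indeed, by the surjectivity of $j_{s',2}$ and Nakayama's lemma, there are $g_1,\dots,g_r\in\cO(S')$ whose germs generate $\km_{s'}$. The point $s'$ is isolated in their zero set $T$, so (a) provides $g_0\in\cO(S')$ with value $0$ at $s'$ and $1$ on $T\setminus\{s'\}$. Then $g_0,\dots,g_r$ generate~$\cI$.

By (a), the monomials of degree $k$ in $g_0,\dots,g_r$ generate $H^0(S',\cI^k)=\ker(j_{s',k})$. As all the $\xi(g_i)$ vanish at $s$, the map $j_{s,k}\circ\xi$ kills this ideal, which is closed and of finite codimension. Hence $j_{s,k}\circ\xi$ is continuous.

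By Krull's intersection theorem, the graph of $\xi$ is the set of pairs $(f,g)$ such that $j_{s,k}(\xi(f))=j_{s,k}(g)$ for all $s$ and $k$. It is therefore closed, and the closed graph theorem shows that $\xi$ is continuous.
\end{proof}

\begin{thm}
\label{equiv}
The functor $S\mapsto\cO(S)$ is an anti-equivalence from the category of Stein spaces and holomorphic maps to the category of Stein algebras and $\CC$-algebra morphisms.
\end{thm}

\begin{proof}
It is essentially surjective by the definition of a Stein algebra, and fully faithful by Theorem \ref{continuity} and (c).
\end{proof}

We end with the application to general Fr\'echet algebras, on which nothing above depends. The role of (a) is now played by a theorem of Arens: finitely many elements of a Fr\'echet algebra generate the unit ideal if no continuous character vanishes on all of them (\cite[Theorem 4.2]{Arens}, combined with Gelfand theory in the completions for the seminorms $\|\cdot\|_n$).

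\begin{thm}
\label{michael}
Every character $\chi$ of a commutative Fr\'echet algebra is continuous.
\end{thm}

\begin{proof}
Let $(x_n)$ be a sequence tending to $0$. The closed unital subalgebra $A$ that it generates is a separable Fr\'echet algebra. For $g_1,\dots,g_r\in A$, the elements $g_i-\chi(g_i)$ generate a proper ideal of $A$, so by Arens' theorem some continuous character of $A$ vanishes on all of them. Theorem \ref{key} shows that $\chi|_A$ is continuous, whence $\chi(x_n)\to0$.
\end{proof}

\end{document}
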